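\documentclass[12pt]{amsart}
\usepackage{a4,amsfonts,amssymb}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand\Z{{\mathbb{Z}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\eE{{\mathcal{E}}}
\newcommand\gG{{\mathcal{G}}}
\newcommand\hH{{\mathcal{H}}}
\newcommand\Sym{{\mathfrak{S}}}
\newcommand\BC{{\mathrm{BC}_{coef}}}
\newcommand\Var{\operatorname{Var}}
\newcommand\dist{\operatorname{dist}}

\newcommand\pf{\begin{proof}}
\newcommand\pfend{\end{proof}}

\begin{document}
\title{The Baum--Connes conjecture for locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for all countable locally indicable groups and their finite extensions. We also prove that an arbitrary countable group satisfies the conjecture with coefficients as soon as its finitely generated subgroups with finite abelianization do. The proof uses iterated skew products of \'etale groupoids, and applies to both the reduced and the full assembly maps.
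\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be a countable discrete group. The Baum--Connes conjecture with coefficients \cite{bch} predicts that the assembly map $K_*^{top}(G;A)\to K_*(A\rtimes_r G)$ is bijective for every $G$-algebra $A$. With the full crossed product in place of the reduced one, we speak of the full conjecture.

The group $G$ is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. This class contains the bi-orderable groups, hence all residually torsion-free nilpotent groups (see \cite{dnr}). By Thurston's stability theorem \cite{thu}, it also contains all groups of compactly supported $C^1$ diffeomorphisms of $\R^d$.

Both conjectures hold for a-T-menable groups \cite{hk} and groupoids \cite{tu99}. The reduced one holds for hyperbolic groups \cite{laf} and fails for certain groups containing expanders \cite{hls}; counterexamples without coefficients were recently announced \cite{oai1,oai2}. Some locally indicable groups, such as torsion-free one-relator groups, are reached by means of actions on trees and of extensions \cite{bbv,oy1,oy2}, and some finite extensions are treated in \cite{sch}. For groups of diffeomorphisms, injectivity results are available under discreteness assumptions \cite{gwy,dt}. The strong Atiyah conjecture is a theorem for all locally indicable groups \cite{jl}, but to our knowledge the Baum--Connes conjecture was open even for residually torsion-free nilpotent groups and $A=\C$.

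In \cite{tu}, building on \cite{sty}, Tu introduced a strong coarse Baum--Connes conjecture with coefficients, which involves wreath products with the symmetric groups. He verified it for spaces that embed coarsely into a Hilbert space. He also showed that, under assumptions on the classifying space, its full version implies injectivity of the full assembly map of a group.

In this paper, we prove that \emph{a countable group satisfies the Baum--Connes conjecture with coefficients if all its finitely generated subgroups with finite abelianization do} (Theorem~\ref{thm:main}). The proof also covers wreath products with symmetric groups. It follows that \emph{every countable virtually locally indicable group satisfies the conjecture with coefficients, reduced and full} (Theorem~\ref{thm:LI}). No finiteness, exactness or coarse embeddability is assumed. As consequences we obtain the Kadison--Kaplansky conjecture for locally indicable groups, and Tu's strong conjectures for all bounded geometry spaces that embed coarsely into them (Theorem~\ref{thm:coarse}).

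The Connes--Thom isomorphism \cite{con} allows one to replace a groupoid by its skew product with a real cocycle. A given $K$-theory class is then carried by a smaller open subgroupoid, which has new cocycles, and one can start again. This combines the towers of Howie \cite{how}, the slowly varying Bott elements of \cite{hk}, and the use of open subgroupoids in controlled $K$-theory \cite{guwy}. The difficulty is that the process has no reason to stop. We overcome it in three steps. First, an entropy argument shows that the finite graphs occurring in towers contain no expanders, uniformly in the height (Section~\ref{sec:triangular}). Next, we show that one can climb a tower of any height, with an error independent of the height, until a loop of bounded length is opened (Proposition~\ref{prop:round}). Finally, we average many such steps, as in the boosting method of \cite{fs}, so that their errors do not add up (Proposition~\ref{prop:iterate}). Since there are finitely many words of bounded length, this process does stop.

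\section{General notation and conventions}
Spaces are locally compact, Hausdorff and second-countable, except in Theorem~\ref{thm:coarse}. We write $|\cdot|$ for the Euclidean norm, and $u_+=\max(u,0)$.

The paper can be read in two ways. Either all crossed products are reduced and all tensor products minimal, or all crossed products are full and all tensor products maximal. We write $\BC$ for the corresponding conjecture with coefficients. Unless otherwise stated, all results hold for both readings. Both sides of the conjecture commute with directed unions of invariant subalgebras, so it suffices to consider separable coefficients.

A separable $\Gamma$-algebra $A$ is \emph{weakly contractible} if $A\cong 0$ in $KK^F$ for every finite subgroup $F$ of $\Gamma$. This property is preserved by restriction to subgroups and by tensor products with separable $\Gamma$-algebras. We use the following criterion of Meyer and Nest \cite{mn}: \emph{a countable group $\Gamma$ satisfies $\BC$ if and only if $K_*(A\rtimes\Gamma)=0$ for all weakly contractible $A$}.

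Until Theorem~\ref{thm:main}, $G$ is a group with a finite generating set $S=S^{-1}$. An \emph{$S$-space} is a space $\Omega$ together with, for each $s\in S$, a homeomorphism $\omega\mapsto s\omega$ between two open subsets of $\Omega$. We require that $s^{-1}$ act as the inverse of $s$, and that every word representing $1\in G$ fix all points at which it is defined. Thus $G$ acts partially on $\Omega$, with \'etale groupoid
$$\gG(\Omega)=\{(g,\omega)\in G\times\Omega\mid \mbox{some word representing $g$ is defined at }\omega\}.$$

A \emph{morphism} of $S$-spaces is a continuous map $f$ such that, whenever $s\omega$ is defined, $sf(\omega)$ is defined and equal to $f(s\omega)$. A function $f$ is \emph{invariant} if $f(s\omega)=f(\omega)$ whenever $s\omega$ is defined, and a subset is invariant if its characteristic function is. Intervals and Euclidean spaces are $S$-spaces on which every $s$ is the identity. Products carry the diagonal action. An open subset $O$ of $\Omega$ is an $S$-space, $s$ being defined at $\omega$ when both $\omega$ and $s\omega$ lie in $O$. Then $\gG(O)$ is an open subgroupoid of $\gG(\Omega)$.

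A \emph{cocycle} on $\Omega$ is a continuous homomorphism $c:\gG(\Omega)\to\R$. The skew product $\Omega\times_c\R$ is the $S$-space $\Omega\times\R$ with $s(\omega,y)=(s\omega,y+c(s,\omega))$. For an integer valued cocycle, $\Omega\times_c\Z$ is defined in the same way.

A \emph{graph} is a finite $S$-space $X$. Its edges join $x$ to $sx$, and $\dist$ denotes the path distance, possibly infinite. A \emph{loop} at $x$ is a word $w$ such that $wx$ is defined and equal to $x$. We denote by $L_\ell(x)$ the number of loops at $x$ of length $\le\ell$. If $f$ is a morphism of graphs, then $L_\ell(x)\le L_\ell(f(x))$.

The loops at $x$ represent the isotropy group of $\gG(X)$ at $x$, a finitely generated subgroup of $G$. If $X$ is connected, every homomorphism from this group to $\Z$ extends to an integer cocycle which vanishes on any prescribed spanning tree. A graph is \emph{terminal} if it is connected and its isotropy groups have finite abelianization. For a connected graph, this means that all integer cocycles vanish on all loops.

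\section{Triangular graphs}\label{sec:triangular}
In this section we study the graphs obtained from a point by taking infinite cyclic covers and finite subgraphs. All estimates will be independent of the number of steps.

\begin{defi}
Let $\Sigma$ be a finite set with an involution $s\mapsto s^{-1}$. A \emph{triangular $\Sigma$-set} is a finite subset $X$ of some $\Z^k$, with a partial bijection for each $s\in\Sigma$, such that $s^{-1}$ acts as the inverse of $s$ and such that, for every $i$, the integer $(sx)_i-x_i$ depends only on $s$ and $x_1,\ldots,x_{i-1}$. A graph is \emph{triangular} if it is isomorphic to a triangular $S$-set.
\end{defi}

The one-point graph is triangular. So are subsets and products of triangular graphs, and finite subsets of $X\times_b\Z$ when $X$ is triangular. A triangular graph is also a triangular $\Sigma$-set when $\Sigma$ is the set of words in $S$ of length $\le L$.

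Let $X$ be a triangular $\Sigma$-set, and $\kappa=\#\Sigma$. The \emph{cell} $Q_i(x)$ of level $i$ is the set of points of $X$ whose first $i$ coordinates are those of $x$. If $sx$ is defined, then $s$ maps the part of its domain lying in $Q_{i}(x)$ onto the part of its range lying in $Q_{i}(sx)$, and on this part it translates the coordinate of index $i+1$ by a constant.

Given a probability measure $\mu$ on $X$, let $\nu_s(x)=\min(\mu(x),\mu(sx))$ if $sx$ is defined, and $\nu_s(x)=0$ otherwise. Then $s$ carries $\nu_s$ to $\nu_{s^{-1}}$. We say that $\mu$ \emph{has gap} $\lambda\in(0,1]$ if, for all $f:X\to\C$,
$$\lambda\Var_\mu(f)\le\eE(f):=\sum_{s\in\Sigma}\int|f(sx)-f(x)|^2\,d\nu_s(x).$$

\begin{lem}\label{lem:entropy}
Suppose that $\mu$ has full support and gap $\lambda$. Let $p_i(x)=\mu(Q_i(x))/\mu(Q_{i-1}(x))$. Then $\sum_{i=1}^k\int(1-p_i)\,d\mu\le 9\kappa/\lambda$.
\end{lem}

\pf
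For a measure $\nu$ on $X$, define $\nu$-almost everywhere
$$r_i^\nu(x)=\frac{1}{\nu(Q_{i-1}(x))}\sum_{x'\in Q_{i-1}(x)}\nu(x')\,\mathrm{sgn}(x_i-x'_i).$$
The function $r_i^\mu$ has mean zero on each cell $Q$ of level $i-1$. Let $q_1,q_2,\ldots$ be the relative masses of the cells of level $i$ in $Q$, ordered by the $i$-th coordinate. Cut $[-1,1]$ into consecutive intervals of lengths $2q_j$. The values of $r_i^\mu$ on $Q$ are the midpoints of these intervals, so the mean of $(r_i^\mu)^2$ on $Q$ is $(1-\sum_j q_j^3)/3$. Therefore
$$\Var_\mu(r_i^\mu)=\frac13\int(1-p_i^2)\,d\mu\ge\frac13\int(1-p_i)\,d\mu.$$

Let $H_i(s)=\sum_Q\nu_s(Q)\log(\nu_s(Q)/\mu(Q))$, the sum being over the cells of level $i$. Since $\nu_s\le\mu$, we have $-1/e\le H_i(s)\le0$. On a cell of level $i-1$, $|r_i^\mu-r_i^{\nu_s}|$ is at most the $\ell^1$ distance between the conditional laws of $x_i$ under $\nu_s$ and under $\mu$. Pinsker's inequality and the chain rule for relative entropy give
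$$\int|r_i^\mu-r_i^{\nu_s}|^2\,d\nu_s\le2\,(H_i(s)-H_{i-1}(s)).$$
By triangularity, $r_i^{\nu_s}(x)=r_i^{\nu_{s^{-1}}}(sx)$. Hence
$$\eE(r_i^\mu)\le4\sum_s\int|r_i^\mu-r_i^{\nu_s}|^2\,d\nu_s\le8\sum_s(H_i(s)-H_{i-1}(s)).$$
Summing over $i$, we get $\lambda\sum_i\Var_\mu(r_i^\mu)\le8\kappa/e\le3\kappa$.
\pfend

\begin{prop}\label{prop:atom}
There exists $a=a(\kappa,\lambda)>0$ such that every probability measure with gap $\lambda$ on a triangular $\Sigma$-set has an atom of mass $\ge a$.
\end{prop}

\pf
After discarding the points of mass zero, we may assume that $\mu$ has full support. Let $a_i$ be the largest mass of a cell of level $i$. Thus $a_0=1$, and we want a lower bound for $a_k$. Let $\delta=\lambda/(8\kappa)$. Suppose that $a_i\ge a'>0$. The constants $N$ and $\beta$ below depend only on $a'$, $\kappa$ and $\lambda$.

Let $F_0$ be a cell of level $i$ of mass $\ge a'$. Let $F_{j+1}$ be the union of $F_j$ and of the cells of level $i$ that meet some $sF_j$. Then $F_j$ consists of at most $(\kappa+1)^j$ cells, and
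$$\lambda a'\mu(X\setminus F_j)\le\eE(1_{F_j})\le2\kappa\,\mu(F_{j+1}\setminus F_j).$$
Thus $\mu(X\setminus F_j)\le(1-\lambda a'/(2\kappa))^j$. So there is a union $F$ of at most $N$ cells of level $i$ with $\mu(F)\ge1-\delta$.

\emph{First estimate.} Suppose that $j\ge i$ and $\sum_{i<l\le j}\int(1-p_l)\,d\mu\le1/2$. Then
$$Na_j\ge\int_F\frac{\mu(Q_j(x))}{\mu(Q_i(x))}\,d\mu(x)=\int_F\prod_{i<l\le j}p_l\,d\mu\ge\frac12-\delta\ge\frac38.$$

\emph{Second estimate.} Suppose that $i<k$. The differences $(sx)_{i+1}-x_{i+1}$, for $x\in F$ and $s\in\Sigma$, take at most $\kappa N$ values $b$. Let $\Theta$ be the set of $\theta\in\R/\Z$ such that $|e^{2\pi\mathrm{i}\theta b}-1|^2\le\delta$ for all these $b$. By the pigeonhole principle, the Lebesgue measure of $\Theta$ is at least $\beta=\lceil2\pi/\sqrt\delta\,\rceil^{-\kappa N}$. For $\theta\in\Theta$, the function $f_\theta(x)=1_F(x)e^{2\pi\mathrm{i}\theta x_{i+1}}$ satisfies $\eE(f_\theta)\le\kappa\delta+2\kappa\delta$, so
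$$\Big|\int f_\theta\,d\mu\Big|^2=\mu(F)-\Var_\mu(f_\theta)\ge1-\delta-\frac{3\kappa\delta}{\lambda}\ge\frac12.$$
By Parseval's identity, $\sum_{n\in\Z}\mu(F\cap\{x_{i+1}=n\})^2\ge\beta/2$. One of the sets $F\cap\{x_{i+1}=n\}$ therefore has mass $\ge\beta/2$, and $a_{i+1}\ge\beta/(2N)$.

Now start from $i=0$. Apply the first estimate with $j$ as large as possible, then the second one at level $j$ if $j<k$, and repeat. By Lemma~\ref{lem:entropy}, level $k$ is reached after at most $18\kappa/\lambda+1$ repetitions.
\pfend

We deduce a separation property by the usual extraction of an expander (compare \cite{hume}).

\begin{prop}\label{prop:separation}
For every $\eta>0$ there exists an integer $M$ with the following property. If $X$ is a triangular graph and $\mu$ is a probability measure on $X$ whose atoms have mass $\le1/M$, then there exists $f:X\to\R$ such that $|f(sx)-f(x)|\le\eta$ on all edges and $\Var_\mu(f)\ge8$.
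\end{prop}

\pf
Choose an integer $L\ge8/\eta$, and let $\Sigma$ be the set of words of length $\le L$. For $A,B\subset X$, let $e(A,B)$ be the sum of the $\nu_w(x)$ over $w\in\Sigma$ and $x\in A$ such that $wx\in B$. Let $A$ be maximal among the subsets, possibly empty, such that $\mu(A)\le2/3$ and $e(A,X\setminus A)\le\mu(A)/8$.

Suppose that $\mu(A)<1/3$, and let $X'=X\setminus A$. If $A'\subset X'$ and $\mu(A')\le\mu(X')/2$, then $\mu(A\cup A')\le2/3$, so $e(A',X'\setminus A')\ge\mu(A')/8$ by maximality. By Cheeger's inequality for reversible Markov chains \cite{ls}, the normalized restriction of $\mu$ to the triangular $\Sigma$-set $X'$ has gap $1/(64\kappa)$. Proposition~\ref{prop:atom} gives an atom of $\mu$ of mass $\ge2a/3$. This is impossible if we take $M>3/(2a)$.

Hence $1/3\le\mu(A)\le2/3$. From each pair $(x,wx)$ with $w\in\Sigma$, $x\in A$ and $wx\notin A$, delete a point of smaller mass. The deleted mass is at most $e(A,X\setminus A)\le1/12$. There remain sets $A_0\subset A$ and $A_1\subset X\setminus A$, each of mass $\ge1/4$, at distance $>L$ from each other. Take $f=8\min(1,\dist(\cdot,A_0)/L)$.
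\pfend

The next proposition is the only result of this section that the main proof uses.

\begin{prop}\label{prop:W}
For every $\eta>0$ there exists $M$ with the following property. For every triangular graph $X$, there exist $m\ge0$ and a continuous map $W:X\times\R^m\to\R^m$ such that
\begin{itemize}
\item[(i)] $W(x,y)-y$ is bounded;
\item[(ii)] $|W(sx,y)-W(x,y)|\le\eta$ whenever $sx$ is defined;
\item[(iii)] for every $y$, at most $M$ vertices $x$ satisfy $|W(x,y)|\le2$.
\end{itemize}
\end{prop}

\pf
Let $M$ be as in Proposition~\ref{prop:separation}. If $\#X\le M$, take $m=0$. Otherwise, let $\Delta\subset\R^X$ be the compact convex set of probability measures whose atoms have mass $\le1/M$. There exist a partition of unity $\varphi_1,\ldots,\varphi_n$ on $\Delta$ and $\eta$-Lipschitz functions $f_1,\ldots,f_n$ on $X$ such that $\Var_\mu(f_j)\ge7$ when $\varphi_j(\mu)>0$. The map $b_\mu=(\varphi_j(\mu)^{1/2}f_j)_j$ from $X$ to $\R^n$ is $\eta$-Lipschitz, its norm is bounded by a constant $c$ independent of $\mu$, and
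\begin{equation}\label{eq:variance}
\int|u-b_\mu|^2\,d\mu\ge7\qquad(u\in\R^n,\ \mu\in\Delta).
\end{equation}

Let $\nu(u,\mu)$ be the point of $\Delta$ at which $\nu\mapsto\int|u-b_\mu|^2\,d\nu+|\nu|^2$ is minimal. By strict convexity, it is unique and depends continuously on $(u,\mu)$. Let $R$ be a large number. For $y=(u,z)\in\R^n\times\R^X$, let $\mu$ be the point of $\Delta$ nearest to $z/R$, let $\nu=\nu(u,\mu)$, and put
$$W(x,y)=(u-b_\mu(x),\,z-R\nu).$$
Properties (i) and (ii) are clear.

Suppose that $|W(x,y)|\le2$ for $M$ vertices $x$. Comparing $\nu$ with the uniform measure on these vertices, we get $\int|u-b_\mu|^2\,d\nu\le5$. Moreover, $|u-b_\mu|\le2+2c$ on $X$, and $|\mu-\nu|\le|z/R-\nu|\le2/R$. For $R$ large enough, independently of $y$, this contradicts (\ref{eq:variance}).
\pfend

\section{Towers of groupoids}
This section introduces the homotopies along which $K$-theory classes will be transported, and a way to combine them.

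\begin{defi}
A \emph{tower} of height $m$ over an $S$-space $Y$ is a sequence of $S$-spaces $\Omega_0,\ldots,\Omega_m$, where $\Omega_0$ is open in $Y$ and $\Omega_{i+1}$ is open in $\Omega_i\times_{c_i}\R$ for some cocycle $c_i$ on $\Omega_i$. We denote the tower by its top floor $\Omega=\Omega_m\subset Y\times\R^m$. It is \emph{trivial} over an invariant subset $Z$ of $Y$ if $\Omega$ contains $Z\times\R^m$ and all the cocycles vanish over $Z$.
\end{defi}

Towers pull back along morphisms $Y'\to Y$. Two towers over invariant open subsets of $Y$ which agree over the intersection can be glued.

Let $X$ be a graph, $J$ a compact interval, and $\Omega$ a tower over $X\times J$. We say that a point $(x,t,y)$ of $\Omega$ lies \emph{over $x$, at time $t$}. For a continuous map $U$ from $\Omega$ to a Euclidean space, let
$$\nabla U(p)=\max_s|U(sp)-U(p)|,$$
where $s$ runs over the generators defined at $p$, and $\max\emptyset=0$. We say that $U$ is \emph{$T$-admissible} if the set $\{|U|\le T\}$ is compact and if, at every point $(x,t,y)$ of this set, all the generators defined at $x$ are defined. This condition gets stronger as $T$ increases.

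\begin{defi}
A \emph{deformation} of a graph $X$ is a tower $\Omega$ of some height $m$ over $X\times[0,1]$, together with a continuous map $U:\Omega\to\R^m$, such that for $t\le1/4$ the tower is trivial and $U(x,t,y)=y$.
\end{defi}

\begin{defi}
A \emph{chart} on an $S$-space $\Omega$ is a pair $(\psi,\chi)$, where $\psi:\Omega\to[0,1]$ is a continuous invariant function and $\chi$ is a morphism from $\{\psi>0\}$ to a triangular graph. The set $\{\psi>0\}$ is the \emph{domain} of the chart. A point is \emph{terminal} if it lies in the domain of a chart with values in a terminal graph.
\end{defi}

The terminal points form an invariant open set. Charts pull back along morphisms.

\begin{lem}\label{lem:insert}
Let $(\Omega,U)$ be a $T$-admissible deformation of $X$, and $(\psi,\chi)$ a chart on $\Omega$ with values in $X'$. Let $w:\Omega\to[w_0,1]$ be continuous and invariant, with $w_0>0$. Suppose that $\psi=0$ and $w=1$ for $t\le1/4$. Let $(\Omega',U')$ be a $(T/w_0)$-admissible deformation of $X'$, of height $m'$. For $\psi(p)>0$ and $y\in\R^{m'}$, write $q(p,y)=(\chi(p),\psi(p),y)$. Put
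\begin{eqnarray*}
\Omega''&=&\{(p,y)\in\Omega\times\R^{m'}\mid\psi(p)=0\mbox{ or }q(p,y)\in\Omega'\},\\
U''(p,y)&=&\big(U(p),\,w(p)\,U'(q(p,y))\big),
\end{eqnarray*}
where $U'(q(p,y))$ is read as $y$ when $\psi(p)=0$. Then $(\Omega'',U'')$ is a $T$-admissible deformation of $X$, and
$$\nabla U''(p,y)^2\le\nabla U(p)^2+w(p)^2\,\nabla U'(q(p,y))^2,$$
where the last term is zero if $\psi(p)\le1/4$. Every chart $(\psi',\chi')$ on $\Omega'$ gives a chart $(\psi\cdot(\psi'\circ q),\chi'\circ q)$ on $\Omega''$.
\end{lem}

We say that $(\Omega'',U'')$ is obtained by \emph{inserting} $(\Omega',U')$ along $(\psi,\chi)$ with weight $w$.

\pf
Over $\{\psi>0\}$, take the pull-back of the tower $\Omega'$ along the morphism $(\chi,\psi)$. Over $\{\psi<1/4\}$, take the trivial tower. They agree over the intersection, and define the tower $\Omega''$ over $\Omega$, hence over $X\times[0,1]$. The map $q$ is a morphism. This gives the inequality and the last assertion.

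Suppose that $|U''(p,y)|\le T$. Then $p$ lies in the compact set $\{|U|\le T\}$. If $\psi(p)\le1/4$, then $|y|\le T/w_0$. If $\psi(p)\ge1/4$, then $q(p,y)$ lies in the compact set $\{|U'|\le T/w_0\}$. So $\{|U''|\le T\}$ is compact. Moreover, a generator defined at the image of $p$ in $X$ is defined at $p$. If $\psi(p)>0$, it is then defined at $\chi(p)$, hence at $q(p,y)$. In all cases it is defined at $(p,y)$.
\pfend

\section{Deformation to terminal graphs}
We want a deformation of the one-point graph in which $U$ varies slowly along the generators and is large, at time $1$, at all points which are not terminal. We first try only to open one short loop.

\begin{defi}
Let $\Omega$ be a tower over $X\times[0,1]$. A point $p$ over $x$ is \emph{$\ell$-good} if it is terminal, or if it lies in the domain of a chart $(\psi,\chi)$ such that $L_\ell(\chi(p))<L_\ell(x)$.
\end{defi}

In the next two lemmas we fix $\eta\in(0,1]$, $\ell=\lceil6/\eta\rceil$ and $T\ge7$. We put $I=(-1/4,1/4)$ and $\Lambda=4(T+1)$. In the first lemma we pass to an infinite cyclic cover. The point is that the new coordinate of $U$ is invariant at the end of the operation, so that it no longer contributes to $\nabla U$.

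\begin{lem}\label{lem:step}
Let $C$ be a connected graph with a base vertex $a$, such that $d:=\eta\dist(a,\cdot)\le T+3$. Let $b$ be an integer cocycle on $C$ which vanishes on a geodesic spanning tree rooted at $a$, and on all loops at $a$ of length $\le\ell$. On $C\times_b\Z$, let $d'=\eta\dist((a,0),\cdot)$ and $C'=\{d'\le T+3\}$. Identify $C'\times I$ with an open subset of $C\times_b\R$ by $(x,n,\tau)\mapsto(x,n+\tau)$.

Let $\sigma(t)=\min(1,(t-1)_+)$. There exists a $T$-admissible map
$$U=(U_0,U_1):(C\times[0,4])\times_{\sigma b}\R\to\R^2$$
such that $\nabla U\le2\eta$ and
\begin{itemize}
\item[(i)] $U=(d-2,y)$ at time $0$;
\item[(ii)] $U_0\ge d-2$ everywhere, and $|U|\ge2$ over $a$;
\item[(iii)] at time $4$, $U=(d'-2,\Lambda\tau)$ on $C'\times I$, and $|U|>T$ outside $C'\times I$.
\end{itemize}
\end{lem}

\pf
An edge having an end where $d<2$ closes up, with the spanning tree, into a loop at $a$ of length $\le4/\eta+2\le\ell$. So $b$ vanishes on such edges. Note also that $d'(a,n)>6$ for $n\ne0$.

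Choose $\delta>0$ with $\delta\max|b|\le\eta$, and let
$$h(x,y)=\delta y+(2-d(x))_+\,\max(-1,\min(4y,1)).$$
Considering separately the edges on which $b=0$ and those on which $b\ne0$, we see that $\nabla h\le\eta$ for every value of $\sigma$.

Write $y=n+\tau$ with $n\in\Z$ and $|\tau|\le1/2$. Let $\omega(\tau)\in[-2,T+1]$ be continuous, equal to $-2$ for $|\tau|\le1/4$ and to $T+1$ for $|\tau|\ge3/8$. Put
$$\rho(x,y)=\max\big(\min(d'(x,n)-2,\,T+1),\ \omega(\tau)\big).$$
This function is continuous, $\rho\ge d-2$, and $\{\rho\le T\}$ is compact. Let $g(y)$ be continuous, $1$-periodic, and equal to $\Lambda\tau$ for $|\tau|\le3/8$. When $\sigma=1$, we have $\nabla\rho\le\eta$ and $\nabla g=0$.

We define $U$ by affine interpolation in $t$ between the following values:
$$\begin{array}{c|ccccc}
t&0&1&2&3&4\\ \hline
\sigma&0&0&1&1&1\\
U&(d-2,y)&(d-2,h)&(d-2,h)&(\rho,h)&(\rho,g).
\end{array}$$
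For $t\le3$ the second coordinate is proper, and for $t\ge3$ the first one is $\rho$. So $U$ is $T$-admissible. The bound on $\nabla U$, properties (i) and (iii), and the first part of (ii) follow from the definitions.

It remains to show that $|U|\ge2$ over $a$. If $t\le2$ or $|y|\le1/4$, then $U_0=-2$. If $|y|\ge1/4$, then $h(a,y)$ has the sign of $y$ and absolute value $\ge2$, which settles the case $2\le t\le3$. Let $t\ge3$. If $1/4\le|y|\le3/8$, then $g(y)$ also has the sign of $y$ and absolute value $\ge2$, so $|U_1|\ge2$. If $|y|\ge3/8$, then $|\tau|\ge3/8$ or $n\ne0$, so $U_0=\rho\ge4$.
\pfend

\begin{lem}\label{lem:path}
Let $X$ be a triangular graph, $\alpha\in X$, and $d=\min(\eta\dist(\alpha,\cdot),T+3)$. There exist a tower $\Omega$ of some height $m$ over $X\times[0,1]$ and a $T$-admissible map $U:\Omega\to\R\times\R^m$, with first coordinate $U_0$, such that $\nabla U\le2\eta$ and
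\begin{itemize}
\item[(i)] near time $0$, the tower is trivial and $U=(d-2,y)$;
\item[(ii)] $U_0\ge-2$ everywhere, and $|U|\ge2$ over $\alpha$;
\item[(iii)] every point over $\alpha$ at time $1$ with $U_0\le1$ is $\ell$-good.
\end{itemize}
\end{lem}

\pf
\emph{The graphs.} Let $C_0=\{\eta\dist(\alpha,\cdot)\le T+3\}\subset X$, with base vertex $a_0=\alpha$. Suppose that $(C_i,a_i)$ has been defined. We stop if one of the following holds:
\begin{itemize}
\item[(a)] $C_i$ is terminal;
\item[(b)] some integer cocycle on $C_i$ is nonzero on a loop at $a_i$ of length $\le\ell$.
\end{itemize}
Otherwise, there is a cocycle $b_i$ on $C_i$ which satisfies the assumptions of Lemma~\ref{lem:step} and is nonzero on some loop. Let $C_{i+1}$ be the corresponding graph $C'$, and $a_{i+1}=(a_i,0)$.

The morphism $C_{i+1}\to C_i$ is onto on vertices, since geodesics lift. If it is bijective on vertices, then $C_{i+1}$ has fewer edges than $C_i$, since some loop does not lift to a loop. The graphs $C_i$ have bounded degree and bounded radius. So the process stops, at some $C_k$.

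Let $d_i=\eta\dist(a_i,\cdot)$ on $C_i$. By induction, using $\eta\ell\le7\le T$, the graph $C_i$ is triangular and its morphism to $X$ has the following properties.
\begin{itemize}
\item[(1)] At a vertex where $d_i\le T+2$, all the generators defined at the image in $X$ are defined.
\item[(2)] The loops of length $\le\ell$ at $a_i$ and at $\alpha$ are the same. In particular, $d_i>6$ at every vertex over $\alpha$ other than $a_i$.
\end{itemize}

\emph{The tower.} We work over a longer time interval, and rescale it to $[0,1]$ at the end. Let $\Omega$ be a tower over $X\times[-1,t_1]$, let $O$ be an open subset of its fibre at time $t_1$, and let $t_2>t_1$. Pull the tower back to $X\times[-1,t_2]$ by $t\mapsto\min(t,t_1)$. Remove from the top floor the points at times $\ge t_1$ which are not in $O\times[t_1,t_2]$. The removed set is closed, so we still have a tower. We call it the \emph{prolongation along $O$}.

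For $i=0,\ldots,k$, we construct a tower of height $i$ over $X\times[-1,4i]$ and a $T$-admissible map $U$ to $\R\times\R^i$, satisfying $\nabla U\le2\eta$, (i) near the initial time, (ii), and
\begin{itemize}
\item[$(*)$] the fibre at time $4i$ contains $C_i\times I^i$ as an open subset, $U=(d_i-2,\Lambda\tau)$ on this subset, and $|U|>T$ on the rest of the fibre.
\end{itemize}
For $i=0$, take $X\times[-1,0]$ and $U=d-2$.

To go from $i$ to $i+1$, prolong along $C_i\times I^i$ up to time $4i+4$. Take the skew product by the cocycle which is $0$ for $t\le4i$ and $\sigma(t-4i)b_i$ afterwards, and call the new coordinate $y$. Let $(U'_0,U'_1)$ be given by Lemma~\ref{lem:step} for $(C_i,b_i)$, with time shifted by $4i$. The new map is $(U,y)$ for $t\le4i$, and $(U'_0,\Lambda\tau,U'_1)$ for $t\ge4i$, where $\tau\in I^i$. The two formulas agree at time $4i$. The coordinate $y$ in the first and the coordinates $\tau$ in the second are invariant, so the bound $2\eta$ is preserved. Admissibility follows from $(*)$, from the compactness of $\{\tau\in I^i\mid|\Lambda\tau|\le T\}$, and from (1) together with $U'_0\ge d_i-2$. Property (ii) holds over $a_i$ by Lemma~\ref{lem:step}, and over the other vertices above $\alpha$ by (2). Property $(*)$ for $i+1$ follows from Lemma~\ref{lem:step}(iii).

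\emph{The last step.} In case (a), prolong along $C_k\times I^k$ for one unit of time, keeping $U$ constant in time. Let $\theta$ be the time elapsed in this last unit, extended by $0$ to earlier times. Then $\theta$ and the projection to $C_k$ form a chart. So all points at the final time are terminal.

In case (b), let $b$ be the cocycle in question, and choose $\delta>0$ with $\delta\max|b|\le\eta$. Prolong along $C_k\times I^k$ for two units of time, add a coordinate $y$ as above, and use the map $(d_k-2,\Lambda\tau,U_1)$. During the first unit, the cocycle is zero and $U_1$ goes affinely from $y$ to $\delta y$. During the second, $U_1=\delta y$ and the cocycle goes affinely from $0$ to $b$. Then prolong along $\{|\delta y|<T+2\}$ for one more unit, keeping $U$ constant in time, and define $\theta$ as before. Admissibility, the bound $2\eta$ and (ii) are preserved.

Let $p$ be a point over $\alpha$ at the final time with $U_0(p)\le1$, and let $y_0$ be its last coordinate. By (2), $p$ lies over $a_k$. Let $\psi$ be $\theta$ times the distance from $y-y_0$ to $\frac12+\Z$. On $\{\psi>0\}$, let $\chi=(x,n)$, where $x$ is the coordinate in $C_k$ and $n$ is the integer nearest to $y-y_0$. This is a chart with values in a finite subset of $C_k\times_b\Z$, and $\chi(p)=(a_k,0)$. By (b) and (2), $L_\ell(\chi(p))<L_\ell(\alpha)$.
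\pfend

\begin{prop}\label{prop:vertex}
Let $\eta\in(0,1]$ and $\ell=\lceil6/\eta\rceil$. For every triangular graph $X$, every $\alpha\in X$ and every $T>0$, there is a $T$-admissible deformation $(\Omega_\alpha,U_\alpha)$ of $X$ such that $\nabla U_\alpha\le2\eta$, and such that every point over $\alpha$ at time $1$ with $|U_\alpha|\le1$ is $\ell$-good.
\end{prop}

\pf
We may assume that $T\ge5$. Let $(\Omega,U)$ and $d$ be given by Lemma~\ref{lem:path} for $T+2$. For $u\in\R$, write $\bar u=\min(1,u_+)$. Let $\Omega_\alpha$ be the pull-back of $\Omega$ along the morphism
$$X\times[0,1]\times\R\to X\times[0,1],\qquad(x,t,u)\mapsto(x,(2t-1)_+\,\bar u).$$
It is a tower of height $m+1$ over $X\times[0,1]$. Put
$$U_\alpha=\left\{\begin{array}{ll}
\big(u+(4t-1)_+(d-2-\bar u),\ y\big)&\mbox{if }t\le1/2,\\
U+(u-\bar u,0)&\mbox{if }t\ge1/2.
\end{array}\right.$$
This is a deformation, and $\nabla U_\alpha\le2\eta$. Where $t\le1/2$ or $u\le0$, the tower is trivial and $U_\alpha-(u,y)$ is bounded. Where $t\ge1/2$ and $u\ge0$, the inequalities $|U_\alpha|\le T$ and $U_0\ge-2$ imply $|U|\le T+2$ and $u\le T+3$. So $U_\alpha$ is $T$-admissible.

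Consider a point over $\alpha$ at time $1$. If $u\le0$, the first coordinate of $U_\alpha$ is $u-2$. If $0\le u\le1$, then $|U_\alpha|=|U|\ge2$. Hence $|U_\alpha|\le1$ forces $u>1$ and $U_0\le1$. The image of the point in $\Omega$ is then at time $1$, and Lemma~\ref{lem:path}(iii) applies.
\pfend

We now treat all vertices at once. It is essential that $\ell$ depend neither on $X$ nor on $T$.

\begin{prop}\label{prop:round}
For every $\eta\in(0,1]$ there exists $\ell$ with the following property. For every triangular graph $X$ and every $T>0$, there is a $T$-admissible deformation $(\Omega,U)$ of $X$ such that $\nabla U\le\eta$, and such that every point at time $1$ with $|U|\le1$ is $\ell$-good.
\end{prop}

\pf
Let $M$ and $W$ be given by Proposition~\ref{prop:W} for $\eta/2$. Let $\ell$ and $(\Omega_\alpha,U_\alpha)$ be given by Proposition~\ref{prop:vertex} for $\eta/(4\sqrt M)$. Start with the trivial tower $X\times[0,1]\times\R^m$ and the map
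$$y+\min(1,(4t-1)_+)\,(W(x,y)-y).$$
This is a $T$-admissible deformation. For $\alpha\in X$, the function
$$\psi_\alpha(x,t,y)=(2t-1)_+\min\big(1,(2-|W(\alpha,y)|)_+\big)$$
is invariant, and forms a chart with the projection to $X$. Insert the deformations $(\Omega_\alpha,U_\alpha)$ along these charts, one after the other, with weight $1$. At each point, at most $M$ of the $\psi_\alpha$ are nonzero. So the resulting map satisfies $(\nabla U)^2\le\eta^2/4+M\cdot\eta^2/(4M)\le\eta^2$.

Let $p$ be a point over $x$ at time $1$ with $|U(p)|\le1$. Then $|W(x,y)|\le1$, so $\psi_x(p)=1$. The image of $p$ in $\Omega_x$ lies over $x$ at time $1$ and satisfies $|U_x|\le1$. It is $\ell$-good, hence so is $p$.
\pfend

\begin{prop}\label{prop:iterate}
Let $\eta$ and $\ell$ be as in Proposition~\ref{prop:round}, and let $j\ge0$. For every triangular graph $X$ and every $T\ge1$, there is a $T$-admissible deformation $(\Omega,U)$ of $X$ such that $(\nabla U)^2\le j\eta^2$, and such that every non-terminal point over a vertex $x$ at time $1$ satisfies
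$$|U|^2\ge j/2-L_\ell(x).$$
\end{prop}

\pf
We use induction on $j$, for all $X$ and $T$ simultaneously. For $j=0$, take $X\times[0,1]$ and $U=0$.

Let $j\ge1$, and let $(\Omega,U)$ be given by Proposition~\ref{prop:round}. The set $Z$ of non-terminal points at time $1$ with $|U|\le1$ is compact. Morphisms to graphs are locally constant, and in a chart we may replace $\psi$ by $\min(1,c\psi)$ for any $c>0$. So there are charts $(\psi_i,\chi_i)$ with values in graphs $X_i$, $1\le i\le r$, with the following property: for every $p\in Z$ over $x$, there exists $i$ such that $\psi_i(p)=1$ and $L_\ell(\chi_i(p))<L_\ell(x)$.

For $J\subset\{1,\ldots,r\}$, let
$$\varphi_J=(2t-1)_+\prod_{i\in J}\psi_i\prod_{i\notin J}(1-\psi_i),\qquad X_J=X\times\prod_{i\in J}X_i,$$
and let $\chi_J:\{\varphi_J>0\}\to X_J$ be given by the projection to $X$ and the $\chi_i$. We have $\sum_J\varphi_J\le1$, with equality at time $1$. If $p$ lies over $x$ and $\varphi_J(p)>0$, then $L_\ell(\chi_J(p))\le L_\ell(x)$. The inequality is strict if $p\in Z$, since $J$ then contains an index $i$ as above. Consequently, every non-terminal point $p$ over $x$ at time $1$, whether in $Z$ or not, satisfies
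\begin{equation}\label{eq:progress}
|U(p)|^2-\sum_{\varphi_J(p)>0}\varphi_J(p)\,L_\ell(\chi_J(p))\ge1-L_\ell(x).
\end{equation}

Let $\delta=2^{-r}/j$. Let $w:[0,1]\to[\sqrt\delta/2,1]$ be continuous, with $w(0)=1$ and $w(v)=\sqrt v$ for $v\ge\delta/4$. The induction hypothesis for $j-1$ gives $(2T/\sqrt\delta)$-admissible deformations $(\Omega_J,U_J)$ of the graphs $X_J$. Insert them one after the other, along the charts $(\min(1,\varphi_J/\delta),\chi_J)$ and with the weights $w\circ\varphi_J$. We obtain a $T$-admissible deformation $(\Omega'',U'')$. By Lemma~\ref{lem:insert},
$$(\nabla U'')^2\le\eta^2+\sum_J\varphi_J\,(j-1)\eta^2\le j\eta^2.$$

Let $p''\in\Omega''$ be a non-terminal point over $x$ at time $1$. Its image $p$ in $\Omega$ is not terminal. If $\varphi_J(p)\ge\delta$, its image in $\Omega_J$ is not terminal either, and lies over $\chi_J(p)$ at time $1$. Therefore
\begin{eqnarray*}
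|U''(p'')|^2&\ge&|U(p)|^2+\sum_{\varphi_J(p)\ge\delta}\varphi_J(p)\Big(\frac{j-1}{2}-L_\ell(\chi_J(p))\Big)\\
&\ge&|U(p)|^2+\sum_{\varphi_J(p)>0}\varphi_J(p)\Big(\frac{j-1}{2}-L_\ell(\chi_J(p))\Big)-2^r\delta\,\frac j2.
\end{eqnarray*}
By (\ref{eq:progress}), this is at least $(j-1)/2+1-L_\ell(x)-1/2=j/2-L_\ell(x)$.
\pfend

\begin{theo}\label{thm:tower}
For every $\varepsilon>0$, there exist a tower $\Omega$ of even height $m$ over $[0,1]$ and a $1$-admissible map $V:\Omega\to\R^m$ such that
\begin{itemize}
\item[(i)] $\nabla V\le\varepsilon$;
\item[(ii)] at time $0$, the tower is trivial and $V(y)=cy$ for some $c>0$;
\item[(iii)] every point at time $1$ with $|V|\le1$ is terminal.
\end{itemize}
\end{theo}

\pf
Let $\eta=\min(1,\varepsilon/3)$, let $\ell$ be as in Proposition~\ref{prop:round}, and let $N$ be the number of words of length $\le\ell$. Apply Proposition~\ref{prop:iterate} to the one-point graph on which all generators are defined, with $j=6N$ and $T=\sqrt N$. Add a trivial coordinate to the tower and to $U$ if the height is odd. Then $V=U/\sqrt N$ satisfies $\nabla V\le\sqrt6\,\eta$, and $|V|^2\ge2$ at all non-terminal points at time $1$.
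\pfend

\section{The Baum--Connes conjecture with coefficients}
We fix $n\ge1$ and let $\Gamma=G^n\rtimes\Sym_n$, where the symmetric group permutes the factors. Readers who are not interested in finite extensions may take $n=1$. A subgroup of $\Gamma$ is \emph{terminal} if it has the form $(H_1\times\cdots\times H_n)\rtimes F$, where the $H_j$ are finitely generated subgroups of $G$ with finite abelianization, and $F$ is a subgroup of $\Sym_n$ which normalizes their product.

If $\Omega$ is an $S$-space, then $\Gamma$ acts partially on $\Omega^n$, with groupoid $\gG(\Omega)^n\rtimes\Sym_n$. For a $\Gamma$-algebra $A$, let
$$B(\Omega,A)=C_0(\Omega^n,A)\rtimes\big(\gG(\Omega)^n\rtimes\Sym_n\big).$$
This is also the crossed product by the diagonal partial action of $\Gamma$ (see \cite{exel}). If $O$ is open in $\Omega$, extension by zero gives a homomorphism $B(O,A)\to B(\Omega,A)$. If $Z$ is closed and invariant, restriction gives a homomorphism $B(\Omega,A)\to B(Z,A)$.

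We need Kasparov's equivariant form of the Connes--Thom isomorphism \cite{con,kas1,kas2}: \emph{if a finite group $F$ acts linearly on $\R^n$, then there is an isomorphism
$$K_*\big(B\rtimes(\R^n\rtimes F)\big)\cong K_*\big((B\otimes C_0(\R^n))\rtimes F\big),$$
natural in the $\R^n\rtimes F$-algebra $B$}.

\begin{lem}\label{lem:transport}
Let $\Omega$ be a tower over $[0,1]$ which is trivial at time $0$. Let $\xi\in K_*(B(\Omega,A))$, and let $\xi_t$ be its restriction to the fibre at time $t$. If $\xi_1=0$, then $\xi_0=0$.
\end{lem}

\pf
Let $c$ be a cocycle on an $S$-space $Y$. The group $\R^n$ acts on $B=C_0(Y^n,A)\rtimes\gG(Y)^n$, an element $\theta$ acting through multiplication by the function $(g_j)_j\mapsto\exp(\mathrm{i}\sum_j\theta_jc(g_j))$. The Fourier transform identifies $B\rtimes\R^n$ with the analogous algebra of $Y\times_c\R$, as in \cite[II.5.7]{ren}. This holds for both completions, since it matches covariant representations with covariant representations, and regular ones with regular ones. The identification is $\Sym_n$-equivariant, so we get a natural isomorphism
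$$K_*\big(B(Y\times_c\R,A)\big)\cong K_*\big(B(Y,A\otimes C_0(\R^n))\big).$$

Let $m$ be the height of the tower, and $A'=A\otimes C_0(\R^n)^{\otimes m}$. Composing these isomorphisms with the extensions by zero, we go down the tower and obtain a map
$$K_*(B(\Omega,A))\to K_*(B([0,1],A'))=K_*\big(C([0,1]^n,A')\rtimes\Gamma\big).$$
The same construction applies to each fibre, and commutes with restriction. Evaluations at $(0,\ldots,0)$ and at $(1,\ldots,1)$ are equivariantly homotopic, so $\xi_0$ and $\xi_1$ have the same image in $K_*(A'\rtimes\Gamma)$. At time $0$ the tower is trivial, so the map is an isomorphism for this fibre.
\pfend

\begin{lem}\label{lem:vanish}
Suppose that all terminal subgroups of $\Gamma$ satisfy $\BC$, and that $A$ is weakly contractible. Let $O$ be an $S$-space which is covered by the domains of finitely many charts with values in terminal graphs. Then $K_*(B(O,A))=0$.
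\end{lem}

\pf
Each $\Gamma$-invariant open subset $Y$ of $O^n$ defines an ideal $I(Y)$ of $B(O,A)$. Unions correspond to closed sums of ideals, and finite intersections to intersections. By the Mayer--Vietoris sequence and the continuity of $K$-theory, it suffices to cover $O^n$ by invariant open sets $Y$ such that $K_*(I(Y'))=0$ for all invariant open $Y'\subset Y$.

Let $(\psi_i,\chi_i)$, $1\le i\le r$, be the charts. Choose a base vertex in the target of $\chi_i$, with isotropy group $H_i$, and for each vertex an element of $G$ carrying the base vertex to it. Composing with $\chi_i$, we get a locally constant map $g_i:\{\psi_i>0\}\to G$ such that $g_i(g\omega)^{-1}\,g\,g_i(\omega)\in H_i$ for every arrow $(g,\omega)$ over this set.

Let $\Psi:O^n\to(\R^r)^n$ be given by $(\psi_i)_i$ in each factor. Let $z=(z_1,\ldots,z_n)$ be in its image, and let $F$ be the stabilizer of $z$ in $\Sym_n$. Let $i_j$ be the index of the first positive coordinate of $z_j$. Choose an open ball centered at $z$ on which these $n$ coordinates remain positive, and which is disjoint from its translates by $\Sym_n\setminus F$. Let $Y_0$ be its preimage under $\Psi$, and $Y=\Sym_nY_0$. These invariant open sets $Y$ cover $O^n$.

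The ideal $I(Y)$ is Morita equivalent to $C_0(Y_0,A)\rtimes\hH$, where $\hH=(\gG(O)^n|_{Y_0})\rtimes F$. The map $(\omega_j)_j\mapsto(g_{i_j}(\omega_j))_j$ from $Y_0$ to $G^n$ is $F$-equivariant. It conjugates the canonical homomorphism $\hH\to\Gamma$ into a homomorphism $c$ with values in the terminal subgroup $K=(\prod_jH_{i_j})\rtimes F$. So we may assume that $\hH$ acts on $A$ through $c$.

The group $K$ acts on the skew product groupoid $\hH\times_cK$. The semidirect product $(\hH\times_cK)\rtimes K$ is the product of $\hH$ with the pair groupoid of $K$, and its canonical homomorphism to $K$ restricts to $c$ on $\hH$. Hence $I(Y)$ is Morita equivalent to $\big(C^*(\hH\times_cK)\otimes A\big)\rtimes K$. The coefficient algebra is weakly contractible, so $K_*(I(Y))=0$. The same argument applies to every invariant open subset of $Y$.
\pfend

Let $D$ be a nuclear $\Gamma$-algebra. We represent $B(\Omega,A\otimes D)$ faithfully and nondegenerately on a Hilbert space $H$; in the reduced case, we take a sum of regular representations. We then have commuting representations of $A$ and of $C_0(\Omega^n,D)$ on $H$, and partial isometries $v_\gamma$, $\gamma\in\Gamma$, which implement the partial action. The projection $e_\gamma=v_\gamma v_\gamma^*$ corresponds to the open set on which $\gamma^{-1}$ is defined, and
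$$v_1=1,\quad v_\gamma^*=v_{\gamma^{-1}},\quad v_\gamma v_{\gamma'}=e_\gamma v_{\gamma\gamma'},\quad v_\gamma a=\gamma(a)v_\gamma\quad(a\in A).$$
We denote by $u_\gamma$ the canonical unitary multipliers of $A\rtimes\Gamma$.

\begin{lem}\label{lem:Phi}
The formula $\Phi(\lambda+\sum a_\gamma u_\gamma)=\lambda+\sum a_\gamma v_\gamma$ defines a completely contractive map on the unitization of $A\rtimes\Gamma$.
\end{lem}

\pf
In the reduced case, the regular representation at $\omega\in\Omega^n$ acts on $\ell^2(\Gamma_\omega,H_0)$, where $\Gamma_\omega$ is the set of elements of $\Gamma$ defined at $\omega$ and $H_0$ is a representation of $A\otimes D$. There, $\Phi$ is the compression of the regular representation of $A\rtimes\Gamma$ on $\ell^2(\Gamma,H_0)$.

In the full case we use a Naimark dilation (compare \cite{aba}). For a finite family $(\gamma_i)$, the matrix $\mathsf{M}=(v_{\gamma_i^{-1}\gamma_j})$ is self-adjoint and satisfies $\mathsf{M}^2=\mathsf{C}\mathsf{M}$, where $\mathsf{C}\ge1$ is diagonal with entries $\sum_ke_{\gamma_i^{-1}\gamma_k}$. Taking adjoints shows that $\mathsf{C}$ commutes with $\mathsf{M}$, so $\mathsf{M}\ge0$. Thus $\sum_{\gamma,\gamma'}\langle v_{\gamma^{-1}\gamma'}\xi(\gamma'),\xi(\gamma)\rangle$ is a positive form on $C_c(\Gamma,H)$. Left translations and the action $(a\xi)(\gamma)=\gamma^{-1}(a)\xi(\gamma)$, which commutes with the matrices $\mathsf{M}$, define a covariant representation on the Hausdorff completion. Its compression to the copy of $H$ at $\gamma=1$ is $\Phi$.
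\pfend

\begin{theo}\label{thm:main}
Let $G$ be a countable group and $n\ge1$. If all terminal subgroups of $\Gamma=G^n\rtimes\Sym_n$ satisfy $\BC$, then so does $\Gamma$. In particular, if all finitely generated subgroups of $G$ with finite abelianization satisfy $\BC$, then so does $G$.
\end{theo}

\pf
Let $A$ be a weakly contractible $\Gamma$-algebra. We must show that $K_*(A\rtimes\Gamma)=0$. By continuity of $K$-theory we may assume that $G$ is finitely generated, and by suspension it suffices to treat $K_0$.

Let $x=[p]-[q]\in K_0(A\rtimes\Gamma)$, where $q$ is a scalar projection and $p$ is a projection with $p-q\in M_k(A\rtimes\Gamma)$. Choose a self-adjoint element $p_0=q+\sum_\gamma a_\gamma u_\gamma$, the sum being finite, with $\|p-p_0\|\le1/100$. Then $\|p_0^2-p_0\|\le1/50$. Choose the generating set $S$ so that all the $\gamma$ which occur lie in $(S\cup\{1\})^n\Sym_n$. Choose $\varepsilon>0$ such that
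$$\pi\sqrt n\,\varepsilon\sum_\gamma\|a_\gamma\|\le1/100,$$
and let $(\Omega,V)$ and $m$ be given by Theorem~\ref{thm:tower}.

\emph{The Bott unitary.} Since $m$ is even, $E=(\R^m)^n$ is a unitary representation of $\Sym_n$. For $\mathbf{z}=(e,u)\in E\oplus\R$, let $\mathrm{cl}(\mathbf{z})$ be the operator on the complex exterior algebra $\bigwedge E$ which is the sum of the exterior product by $e$, of its adjoint, and of $u$ times the grading operator. It is self-adjoint and $\mathrm{cl}(\mathbf{z})^2=|\mathbf{z}|^2$. Put
$$\beta(\mathbf{z})=-\exp\big(\mathrm{i}\pi\,\mathrm{cl}(\mathbf{z})/\max(1,|\mathbf{z}|)\big).$$
This unitary valued function is $\Sym_n$-equivariant and equals $1$ for $|\mathbf{z}|\ge1$. It is $\pi$-Lipschitz, whatever the value of $m$. Let $D=C_0(\R)\otimes\mathrm{End}(\bigwedge E)$, on which $\Gamma$ acts through $\Sym_n$. Functional calculus on $\beta$ gives an equivariant homomorphism
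\begin{equation}\label{eq:bott}
C_0(\mathbb{T}\setminus\{1\})\to C_0(E,D),
\end{equation}
where $\mathbb{T}$ is the unit circle with the trivial action. By equivariant Bott periodicity it is invertible in $KK^{\Sym_n}$, hence in $KK^\Gamma$.

\emph{A class on the tower.} Define $f:\Omega^n\to D$ by
$$f(\omega)=\beta(V(\omega_1),\ldots,V(\omega_n),\,\cdot\,)-1.$$
Its support lies in the compact set $\{|V|\le1\}^n$. We work in the representation of $B(\Omega,A\otimes D)$ chosen above. Let $\gamma\in(S\cup\{1\})^n\Sym_n$. Since $V$ is $1$-admissible, $fe_\gamma=f$. Since $\nabla V\le\varepsilon$, $\|[v_\gamma,f]\|\le\pi\sqrt n\,\varepsilon$. So the self-adjoint operator $P=\Phi(p_0)$ satisfies $f(P^2-P)=f\,\Phi(p_0^2-p_0)$. Using Lemma~\ref{lem:Phi} and $\|f\|\le2$, we get
$$\|P\|\le1.01,\qquad\|f(P^2-P)\|\le1/25,\qquad\|[P,f]\|\le1/100.$$
Let $z=1+fP$. As $1+f$ is unitary,
\begin{eqnarray*}
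zz^*-1&=&(1+f)[P,f^*]+f(P^2-P)f^*,\\
z^*z-1&=&[P,f^*]+[P,f^*f]P+f^*f(P^2-P).
\end{eqnarray*}
Both have norm less than $1/5$, so $z$ is invertible. The element $1+fq$ is unitary, and
$$\zeta=z\,(1+fq)^*=1+f(P-q)(1+fq)^*$$
belongs to $1+M_k(B(\Omega,A\otimes D))$. Let $\xi\in K_1(B(\Omega,A\otimes D))$ be its class.

\emph{Its two restrictions.} At time $1$, the compact set $\{|V|\le1\}$ is contained in the union $O$ of the domains of finitely many charts with values in terminal graphs. The restriction of $\zeta-1$ to this fibre has its entries in the ideal $B(O,A\otimes D)$. Since $A\otimes D$ is weakly contractible, Lemma~\ref{lem:vanish} gives $\xi_1=0$. By Lemma~\ref{lem:transport}, $\xi_0=0$.

At time $0$, the algebra is $C_0(E,A\otimes D)\rtimes\Gamma$. The function $f$ equals $\beta-1$ up to a dilation of $E$, and commutes with $A\rtimes\Gamma$. Moving $p_0$ to $p$ along a segment, we see that $\xi_0=[1+fp]-[1+fq]$. This is the image of $x$ under the Bott isomorphism $K_0(A\rtimes\Gamma)\cong K_1(C_0(\mathbb{T}\setminus\{1\})\otimes(A\rtimes\Gamma))$, followed by the isomorphism induced by (\ref{eq:bott}). Hence $x=0$.
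\pfend

\begin{theo}\label{thm:LI}
Let $\Gamma$ be a countable group.
\begin{itemize}
\item[(i)] If $\Gamma$ has a locally indicable subgroup of finite index, then $\Gamma$ satisfies both the reduced and the full Baum--Connes conjectures with coefficients.
\item[(ii)] If $N$ is a virtually locally indicable normal subgroup of $\Gamma$, and if $\Gamma/N$ satisfies the reduced conjecture with coefficients, then so does $\Gamma$.
\end{itemize}
\end{theo}

\pf
(i) Let $G$ be a locally indicable subgroup of index $n$. The terminal subgroups of $G^n\rtimes\Sym_n$ are finite, so this group satisfies $\BC$ by Theorem~\ref{thm:main}. It contains a copy of $\Gamma$, and $\BC$ passes to subgroups \cite{ce,mn}.

(ii) By \cite{oy1}, it suffices that the preimages in $\Gamma$ of the finite subgroups of $\Gamma/N$ satisfy the conjecture with coefficients. This follows from (i).
\pfend

In particular, virtually locally indicable groups satisfy the Novikov conjecture, and the torsion-free ones satisfy the Kadison--Kaplansky conjecture: the only idempotents of $C^*_r(\Gamma)$ are $0$ and $1$ (see \cite{bch} for these implications).

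\begin{example}
Theorem~\ref{thm:LI}(i) applies to all countable bi-orderable groups, hence to all countable residually torsion-free nilpotent groups. These include the Torelli groups of closed oriented surfaces and the kernels of $\mathrm{Aut}(F_r)\to GL_r(\Z)$ and $\mathrm{Out}(F_r)\to GL_r(\Z)$ (see \cite{bl}), as well as the kernel of the evaluation at zero $GL_r(\Z[t])\to GL_r(\Z)$.
\end{example}

\begin{example}
By \cite{thu}, a group of $C^1$ diffeomorphisms of a connected manifold is locally indicable if it fixes a point and acts trivially on the tangent space there. Hence Theorem~\ref{thm:LI}(i) applies to every countable group of compactly supported $C^1$ diffeomorphisms of a connected noncompact manifold. Since countable subgroups of $GL_2(\R)$ are a-T-menable \cite{ghw}, Theorem~\ref{thm:LI}(ii) applies to every countable group of $C^1$ diffeomorphisms of a connected surface with a global fixed point.
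\end{example}

Let $M$ be a proper metric space with bounded geometry, and $G(M)$ its coarse groupoid. The strong coarse Baum--Connes conjecture with coefficients of \cite[Definition~4.3]{tu}, reduced or full, asks that $G(M)^n\rtimes\Sym_n$ satisfy $\BC$ for all $n$.

\begin{theo}\label{thm:coarse}
If $M$ embeds coarsely into a countable virtually locally indicable group $\Gamma$, then $M$ satisfies the strong coarse Baum--Connes conjecture with coefficients, reduced and full.
\end{theo}

\pf
By \cite{sty}, $G(\Gamma)=\beta\Gamma\rtimes\Gamma$. So $G(\Gamma)^n\rtimes\Sym_n$ is the groupoid of an action of the virtually locally indicable group $\Gamma^n\rtimes\Sym_n$ on a compact space. By \cite[Theorems~3.13 and~3.14]{tu}, $\BC$ passes from a countable group to such a groupoid, and then to its closed \'etale subgroupoids. The space $M$ is coarsely equivalent to a subset $Y$ of $\Gamma$. Hence $G(M)^n\rtimes\Sym_n$ is Morita equivalent to the closed subgroupoid $G(Y)^n\rtimes\Sym_n$, and we conclude by Theorem~\ref{thm:LI}.
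\pfend

\section{Final remarks}
Section~\ref{sec:triangular} explains why the counterexamples built from expanders cannot be locally indicable. Let $G$ be locally indicable, and let $Y$ be a finite connected subgraph of its Cayley graph. Starting from the map of $Y$ to a point, lift repeatedly to a nontrivial infinite cyclic cover and restrict to the image. As in Lemma~\ref{lem:path}, one reaches a terminal graph. Its isotropy is trivial, so $Y$ embeds into it. Thus $Y$ is triangular, and Proposition~\ref{prop:separation} shows that $G$ does not contain expanders, even in the weak sense.

The method does not extend as it stands to left-orderable groups. Proposition~\ref{prop:atom} becomes false if translations are replaced by order-preserving maps, because monotone expanders exist \cite{by}.

Finally, the tower in the proof of Theorem~\ref{thm:main} depends on the $K$-theory class under consideration. For a locally indicable group $G$, we obtain that the map from the full to the reduced crossed product is an isomorphism in $K$-theory for all coefficients. We have not shown that $G$ has a $\gamma$-element equal to $1$ in $KK^G(\C,\C)$.

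\end{document}
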